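\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\LOCAL}{\ensuremath{\mathsf{LOCAL}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}

\title{\bf Deterministic Distributed Maximal Independent Set\\
in $\log^{7/5+o(1)} n$ Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that computes a maximal independent set (MIS) of an $n$-node graph in $\log^{7/5+o(1)} n$ rounds of the \LOCAL{} model. The best previous bound was $\tilde O(\log^{5/3} n)$, due to Ghaffari and Grunau, and the best lower bound is $\Omega(\log n/\log\log n)$. By a standard reduction, our bound also holds for $(\Delta+1)$-coloring and for $(\deg(v)+1)$-list coloring.

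The fastest earlier algorithms derandomize the steps of Luby's algorithm one after the other. Our main technical result derandomizes $\kappa$ steps together in $O(\log n)$ rounds, provided that the nodes are divided into groups whose average size exceeds the degree by a factor $2^{\Theta(\kappa)}$. We show that such groups can be formed quickly wherever the graph grows fast. Wherever it grows slowly, the individual steps are cheap to derandomize.
\end{abstract}

\section{Introduction and Related Work}

In the \LOCAL{} model \cite{Lin92}, the nodes of an $n$-node graph have unique identifiers and exchange messages with their neighbors in synchronous rounds. The four classic symmetry breaking problems in this model are maximal independent set (MIS), maximal matching, $(\Delta+1)$-vertex coloring, and $(2\Delta-1)$-edge coloring, where $\Delta$ is the maximum degree. MIS is the most general of the four, because each of the others is an MIS problem on an auxiliary graph that the network can simulate \cite{Lub86,Lin92}. How much randomization helps for these problems has been a guiding question of the area from its beginning \cite{Lin92,BE13,Kuh20}.

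\paragraph{Randomized Algorithms and Lower Bounds:}
The algorithms of Luby \cite{Lub86} and of Alon, Babai, and Itai \cite{ABI86} find an MIS in $O(\log n)$ rounds with high probability. A lower bound of $\Omega(\log n/\log\log n)$ was proved for deterministic algorithms by Balliu et al.\ \cite{BBH21}, and recently for randomized algorithms by Khoury and Schild \cite{KS26}. For deterministic $(\Delta+1)$-coloring, the best lower bound is $\Omega(\sqrt{\log n/\log\log n})$ \cite{BBD26}.

\paragraph{Deterministic Algorithms:}
For over two decades, the best deterministic bound for MIS and vertex coloring was $2^{O(\sqrt{\log n})}$, obtained from network decompositions \cite{AGLP89,PS96}. Kuhn \cite{Kuh20} used recursive list coloring to compute a $(\Delta+1)$-coloring in $2^{O(\sqrt{\log\Delta})}\log n$ rounds. Rozho\v{n} and Ghaffari \cite{RG20} gave the first polylogarithmic network decomposition algorithm, and with it the first polylogarithmic MIS algorithm.

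Later improvements came from local rounding, which gives $O(\log^2\Delta\cdot\log n)$ rounds for coloring \cite{GK21} and for MIS \cite{FGG23}. By combining local rounding with clustering, Ghaffari and Grunau lowered the complexity of MIS to $\tilde O(\log^2 n)$ \cite{GG23} and then to $\tilde O(\log^{5/3} n)$ \cite{GG24}. Here $\tilde O$ hides $\poly(\log\log n)$ factors. The latter bound has remained the best one for both MIS and $(\Delta+1)$-coloring.

\paragraph{Maximal Matching:}
More is known about maximal matching. After an $\tilde O(\log^{8/5} n)$-round algorithm by Ghaffari and Grunau \cite{GG26}, Brandt, Latypov, and Schneider \cite{BLS26} obtained the nearly optimal bound $\tilde O(\log n)$. Their algorithm spends $O(\log n)$ rounds to select a pseudorandom preference list for each node from a universal table. We use their selection method as one of our tools.

\subsection{Contributions and Main Ideas}

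Our main result is a faster deterministic MIS algorithm for general graphs.

\begin{theorem}\label{thm:main}
There is a deterministic \LOCAL{} algorithm that computes an MIS of any $n$-node graph in
$\log^{7/5} n\cdot 2^{O(\sqrt{\log\log n})}=\log^{7/5+o(1)} n$ rounds.
\end{theorem}

\begin{corollary}\label{cor:coloring}
Every $(\deg(v)+1)$-list coloring instance, and in particular the $(\Delta+1)$-coloring problem, can be solved deterministically in $\log^{7/5+o(1)} n$ rounds of the \LOCAL{} model.
\end{corollary}

Together with \cite{KS26}, Theorem~\ref{thm:main} shows that, as a function of $n$, randomization saves at most a factor $\log^{2/5+o(1)} n$ for MIS. We do not close this remaining gap. Our algorithm uses large messages and unrestricted local computation. In the following overview, we ignore factors $\log^{o(1)} n$.

\paragraph{The Cost of a Single Step:}
Luby's algorithm consists of $O(\log n)$ steps, each of which removes a constant fraction of the edges in expectation. Suppose that the nodes are divided into clusters of radius $r$, and that each neighborhood meets at most $2^b$ clusters. Then one step can be derandomized in about $r+b^2$ rounds. In a general graph, radius $r$ only guarantees $b=(\log n)/r$. The best choice is $r=\log^{2/3} n$, and this explains the exponent $5/3$.

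\paragraph{Luby's Algorithm with Few Seeds:}
The method of \cite{BLS26} selects seeds that behave like random ones, except that an adversary controls $O(\log n)$ bits for each seed. If every node has its own seed, this is of no use for Luby's algorithm. In a graph of degree $D$, only a $1/D$ fraction of the nodes is marked in a step, and the adversary can prevent all the marks.

We therefore let large groups of nodes share a seed. If a typical group contains $2^{\Theta(\kappa)}$ marks, the adversary can spoil only a $2^{-\Theta(\kappa)}$ fraction of them. This remains true over $\Theta(\kappa)$ consecutive steps, so one selection of seeds pays for all of these steps.

\begin{theorem}\label{thm:seeds}
Let $H$ be an induced subgraph of the network with $h$ nodes and maximum degree $D\ge1$, and let $\kappa$ be an integer with $10\log\log n\le\kappa\le\log n$. Suppose that $V(H)$ is partitioned into at most $2^{-19\kappa}h/D$ groups of weak diameter at most $\kappa$. Then one can deterministically compute, in $O(\log n)$ rounds, an independent set $I$ of $H$ such that only $O(2^{-\kappa}hD)$ edges remain after deleting $I$ and its neighbors.
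\end{theorem}

Lemma~\ref{lem:seeds} extends this theorem to graphs whose degrees vary widely.

\paragraph{Fast Growth and Slow Growth:}
Groups of this size do not always exist, but their absence is useful as well. Let $r=\log^{2/5} n$ and $t=\log^{3/5} n$. A recursion in the style of \cite{GG24} reduces MIS to $r$ phases. In each phase, we are given clusters of radius $r$ such that each neighborhood meets at most $2^t$ of them, and we have to reduce the number of edges by a factor $2^t$. For simplicity, think of a $D$-regular graph. Almost all nodes then lie in clusters of size at least $D/2^{O(t)}$. We call these clusters large, and we distinguish two cases, using a large constant $C$.

\begin{itemize}
\item Some nodes have more than $2^{Ct}$ large clusters within distance $O(r)$. A sparse subset of the clusters is close to almost all such nodes. Assigning each node to a nearby selected cluster gives the groups that Theorem~\ref{thm:seeds} needs. This case takes $rt+\log n$ rounds.
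\item The other nodes have at most $2^{Ct}$ large clusters within distance $O(r)$. For them, we apply the recursion a second time, with $2^{Ct}$ in the role of $n$. It produces clusterings with $b=t/r$, so that $t$ steps take $t(r+t^2/r^2)$ rounds.
\end{itemize}

Both bounds are about $\log n$, and the total over all phases is $r\log n=\log^{7/5} n$.

\paragraph{Relation to Earlier Techniques:}
The tools in Sections~\ref{sec:prelim} and~\ref{sec:slow} are variants of those in \cite{FGG23,GG23,GG24}, and Section~\ref{sec:tables} is an abstract version of an argument from \cite{BLS26}. We prove these tools in the form in which we need them. The new ingredients are the simulation of many steps with few seeds in Section~\ref{sec:luby} and the case distinction by growth in Section~\ref{sec:main}.

\section{Model and Preliminaries}\label{sec:prelim}

\paragraph{Communication Model:}
The network is a graph $G$. Message sizes and local computation are unbounded. The nodes know a polynomial upper bound on the identifiers. Replacing $n$ by this bound, we assume that all identifiers lie in $[n]=\{1,\dots,n\}$, so $G$ has at most $n$ nodes. We also assume that $n$ exceeds a sufficiently large constant.

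Distances are always measured in $G$, and nodes that have been deleted from the current subgraph continue to relay messages. The \emph{weak diameter} of a node set is the largest distance between two of its members.

\paragraph{Notation:}
Logarithms are to base $2$. We write $O^*(f)$ for $f\cdot2^{O(\sqrt{\log\log n})}$, and we fix
\[
B:=2^{\lceil\sqrt{\log\log n}\,\rceil}.
\]
Note that $B=O^*(1)$ and that $2^B$ grows faster than every power of $\log n$. For a function or vector $y$ and a set $A$, we write $y(A)$ for the sum of the values of $y$ on $A$.

For an induced subgraph $H$ of $G$, let $e(H)$ be its number of edges. For $I\subseteq V(H)$, let $H-N[I]$ be obtained from $H$ by deleting $I$ and all neighbors of $I$.

\begin{definition}[Reduction]
An \emph{instance} $(H,M)$ consists of an induced subgraph $H$ of $G$ and a number $M>0$ with $e(H)\le M$ that is known to all nodes. A \emph{$k$-reduction} of the instance is an independent set $I$ of $H$ with $e(H-N[I])\le2^{-k}M$.
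\end{definition}

Whenever we compute several independent sets in a row, we delete each of them and its neighbors before computing the next. Their union is then independent.

\begin{definition}[Clustering]
An \emph{$(r,b)$-clustering} of $H$ assigns to every node of $H$ a \emph{center} in $V(G)$ at distance at most $r$, such that the $H$-neighbors of any node have at most $2^b$ different centers. The nodes with the same center form a \emph{cluster}.
\end{definition}

An $(r,b)$-clustering of $H$ is also one of every induced subgraph of $H$.

\paragraph{Local Rounding:}
Apart from Chernoff bounds, the following is the only result that we use without proof.

\begin{theorem}[Ghaffari and Kuhn \cite{GK21}]\label{thm:defective}
Let $\delta\in(0,1]$. In a graph with $O(\log n)$-bit identifiers and nonnegative edge weights, one can deterministically compute, in $O(1/\delta+\log^* n)$ rounds, a vertex coloring with $O(1/\delta)$ colors in which the monochromatic edges carry at most a $\delta$ fraction of the total weight.
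\end{theorem}

It yields the following version of the rounding method of \cite{FGG23}. There are $\poly(n)$ variables with distinct $O(\log n)$-bit names. Each variable is hosted by a node that knows all coefficients involving this variable.

\begin{lemma}\label{lem:round}
Let $L$ be an affine function, and let $Q(x)=\sum_{\{y,z\}}w_{yz}x_yx_z$, where the sum is over pairs of distinct variables and $w_{yz}\ge0$. Suppose that the hosts of $y$ and $z$ are within distance $r\ge1$ whenever $w_{yz}>0$. Let $\eps\in(0,1]$, and let $x$ be a vector whose entries are multiples of $2^{-b}$ in $[0,1]$. In $O(rb(b/\eps+\log^* n))$ rounds, one can compute a $0/1$-vector $X$ with
\[
L(X)+Q(X)\le L(x)+(1+\eps)Q(x).
\]
\end{lemma}

\begin{proof}
Let $\eta_j=\eps j/b$ and $\delta=\eps/(6b)$. For $j=b,\dots,1$, we turn a vector $x$ of multiples of $2^{-j}$ into a vector $x'$ of multiples of $2^{-j+1}$ such that
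\begin{equation}\label{eq:round}
L(x')+(1+\eta_{j-1})Q(x')\le L(x)+(1+\eta_j)Q(x).
\end{equation}
Chaining these inequalities proves the lemma.

Color the variables by Theorem~\ref{thm:defective}, using the weights $w_{yz}x_yx_z$. Write $Q=Q'+Q''$, where $Q''$ collects the monochromatic terms. Then $Q''(x)\le\delta Q(x)$. We process the color classes in turn. The function $L+(1+\eta_{j-1})Q'$ is jointly affine in the variables of one class. Each variable of the class that is an odd multiple of $2^{-j}$ can therefore move up or down by $2^{-j}$ so that this function does not increase. No value more than doubles, so $Q''(x')\le Q''(x)+3\delta Q(x)$. Since $1+\eta_{j-1}\le2$ and $\eta_j=\eta_{j-1}+6\delta$, we obtain~\eqref{eq:round}.
\end{proof}

\paragraph{A Step of Luby's Algorithm:}
Let $H$ be a graph and let $\theta\ge1$ be a threshold. Order the nodes by increasing degree, breaking ties by identifier. Let $N^+(u)$ be the set of neighbors of $u$ that come later in this order, and let
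\[
x_u:=\frac1{20\max\{\deg(u),\theta\}}.
\]
For a vector $X\in\{0,1\}^{V(H)}$ of \emph{marks}, let $I(X)$ consist of the marked nodes $u$ that have no marked node in $N^+(u)$. This set is independent. We call a node \emph{dominated} if it has a neighbor in $I(X)$. The number of edges removed by deleting $I(X)$ and its neighbors is at least half the total degree of the dominated nodes. The next lemma is the standard analysis of this step \cite{Lub86,ABI86,FGG23}.

\begin{lemma}\label{lem:luby}
In $O(1)$ rounds, one can compute a set $V^*\subseteq V(H)$ and, for each $v\in V^*$, a set $A(v)$ of neighbors of $v$, with the following properties. Define
\[
Q_v(y):=\sum_{\{u,u'\}\subseteq A(v),\,u\ne u'}y_uy_{u'}+\sum_{u\in A(v)}\ \sum_{w\in N^+(u)}y_uy_w .
\]
\begin{enumerate}
\item[(a)] $\sum_{v\in V^*}\deg(v)\ge e(H)/2-\sum_{v:\deg(v)<\theta}\deg(v)$.
\item[(b)] $x(A(v))\in[1/60,4/60]$ for all $v\in V^*$, and $x(N^+(u))\le1/20$ for all $u$.
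\item[(c)] For all marks $X$, the value $X(A(v))-Q_v(X)$ is at most $1$, and it is at most $0$ if $v$ is not dominated.
\item[(d)] If $y\ge0$ satisfies $y(A(v))\in[1/80,1/10]$ and $y(N^+(u))\le1/10$ for all $u$, then $y(A(v))-2Q_v(y)\ge1/120$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a node good if at least a third of its neighbors come earlier, and let $V^*$ be the set of good nodes of degree at least $\theta$. A node that is not good has at least twice as many later neighbors as earlier ones. Hence the later endpoint is good for at least half of the edges, which gives (a).

An earlier neighbor $u$ of $v\in V^*$ has $1/(20\deg(v))\le x_u\le3/60$. We form $A(v)$ by adding earlier neighbors until their total value reaches $1/60$. Every $w\in N^+(u)$ has $x_w\le1/(20\deg(u))$. This gives (b).

For (c), let $m=X(A(v))$. The first sum in $Q_v(X)$ equals $\binom m2$, and $m-\binom m2\le1$. If $v$ is not dominated, then the second sum is at least $m$. For (d), we have $2Q_v(y)\le y(A(v))^2+y(A(v))/5\le0.3\,y(A(v))$.
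\end{proof}

\section{Recursive Clustering and Slow Growth}\label{sec:slow}

In this section, we develop a recursion that produces clusterings, and we use it to handle graphs of slow growth. We begin with the sampling procedure on which it is based.

\subsection{Hitting Sets with Polynomial Slack}

Consider $\poly(n)$ \emph{elements} and \emph{clients}, each hosted by a node. An element $z$ has a cost $c(z)\ge0$ and a set $\Gamma(z)$ of other elements with which it is in conflict. The conflict relation need not be symmetric. A client $v$ has a weight $\omega(v)\ge0$ and a set $A(v)$ of elements. A set $S$ \emph{hits} $v$ if $S\cap A(v)\ne\emptyset$. The following lemma uses the pipelining idea of \cite{GG23,GG24}.

\begin{lemma}\label{lem:hit}
Let $k,r\ge1$ be integers. Suppose that the total cost and the total weight are both at most $1$, and that $|\Gamma(z)|\le2^k$ and $|A(v)|\ge2^{42k}$ for all $z$ and $v$. Suppose also that the members of $\Gamma(z)$ and $A(v)$ are hosted within distance $r$ of $z$ and $v$, respectively. In $O(rk\log^* n)$ rounds, one can compute a set $S$ of elements such that
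\begin{enumerate}
\item[(a)] $c(S)\le2^{-k}$,
\item[(b)] $\Gamma(z)\cap S=\emptyset$ for all $z\in S$, and
\item[(c)] the clients that are not hit by $S$ have total weight at most $2^{-k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p=2^{-17}$ and $\ell=k+1$. We maintain sets $S_0,\dots,S_\ell$. The set $S_0$ contains all elements, and the other sets are initially empty. Each client has a stage $j(v)$, initially $0$, and a set of \emph{witnesses} $A_v\subseteq A(v)\cap S_{j(v)}$, initially $A(v)$. We keep $|A_v|\ge(p/2)^{j(v)}|A(v)|$. A client is \emph{active} while $j(v)<\ell$. Let $\pi(z)=\sum_{j:z\in S_j}p^{\ell-j}$, and define
\[
\Phi=\sum_{v\text{ active}}\omega(v)4^{\ell-j(v)},\qquad
\Psi=\sum_zc(z)\pi(z)+\sum_v\frac{\omega(v)}{|A_v|}\sum_{z\in A_v}\pi(\Gamma(z)).
\]
We run $3\ell$ iterations and ensure that after $\tau$ of them,
\begin{equation}\label{eq:inv}
\Phi\le\Phi_\tau:=4^\ell2^{-\tau}\qquad\text{and}\qquad\Psi\le\Psi_\tau:=2^\ell p^\ell32^\tau .
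\end{equation}
This holds for $\tau=0$.

\emph{One iteration.} There is a $0/1$-variable $X_{z,j}$ for each $j<\ell$ and $z\in S_j$. If it is set to $1$, we add $z$ to $S_{j+1}$. For an active client $v$, let $Y_v=\sum_{z\in A_v}X_{z,j(v)}$ and $\mu_v=p|A_v|$. We have $\mu_v\ge2^{24k-17}\ge100$. If $Y_v\ge\mu_v/2$, the client keeps the witnesses with $X_{z,j(v)}=1$ and advances by one stage. Otherwise it does not change.

The new value of $\pi(z)$ is at most $\hat\pi(z):=\pi(z)+\sum_jX_{z,j}p^{\ell-j-1}$. The new value of $\Psi$ is therefore at most
\[
\hat\Psi(X):=\sum_zc(z)\hat\pi(z)+\sum_v\frac{\omega(v)}{|A_v|}\sum_{z\in A_v}\hat\pi(\Gamma(z))
+\sum_{v\text{ active}}\frac{2\omega(v)}{\mu_v}\sum_{z\in A_v}X_{z,j(v)}\,\hat\pi(\Gamma(z)).
\]
Since $z\notin\Gamma(z)$, this is a multilinear polynomial of degree at most $2$ with nonnegative coefficients. If all variables equal $p$, then $\hat\pi\le2\pi$ and thus $\hat\Psi\le6\Psi$. Consider the objective
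\[
F(X):=\sum_{v\text{ active}}\frac{\omega(v)4^{\ell-j(v)}}{\Phi_\tau}\Big(\frac{Y_v}{\mu_v}-1\Big)^2+\frac{\hat\Psi(X)}{600\Psi_\tau},
\]
which we make multilinear by using $X_{z,j}^2=X_{z,j}$. Its quadratic terms have nonnegative coefficients.

At the point $(p,\dots,p)$, the value of $F$ equals its expectation under independent sampling with probability $p$. Each square has expectation at most $1/\mu_v$, so this value is at most $0.02$. The quadratic part of $F$ is at most $1.01$ at that point. Lemma~\ref{lem:round} with $b=17$ and $\eps=0.01$ thus finds $X$ with $F(X)\le0.04$ in $O(r\log^* n)$ rounds.

It follows that $\hat\Psi(X)\le24\Psi_\tau$. For an active client that does not advance, the square exceeds $1/4$, so these clients contribute at most $0.16\Phi_\tau$ to $\Phi$. The contribution of the other clients drops by a factor of at least $4$. Hence the new value of $\Phi$ is at most $0.41\Phi_\tau$, and \eqref{eq:inv} is maintained.

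\emph{The output.} After $3\ell$ iterations, both $\Phi$ and $\Psi$ are at most $2^{-\ell}$. We output
\[
S=\{z\in S_\ell:\Gamma(z)\cap S_\ell=\emptyset\},
\]
which satisfies (b). As $\pi\ge1$ on $S_\ell$, we have $c(S)\le\Psi$, which gives (a). If a client is not hit, then either it is active, or each of its witnesses $z$ has $\pi(\Gamma(z))\ge1$. The total weight of these clients is at most $\Phi+\Psi\le2^{-k}$.
\end{proof}

\subsection{The Recursion}

The next lemma follows the recursive scheme of \cite{GG24}, which is based on the clustering by head starts of Miller, Peng, and Xu \cite{MPX13}. It is important for us that the lemma starts from an arbitrary set $Z$ of centers and that its cost depends on the local density of $Z$.

\begin{lemma}\label{lem:recursion}
Let $r$ and $a$ be integers with $8B\le r\le\log n$ and $r\le a$. There is an integer $b$ with $\max\{B,a/r\}\le b=O^*(a/r)$ for which the following holds. Assume that a $b$-reduction of any instance with a given $(3r,b)$-clustering can be computed in $T$ rounds. Let $(H,M)$ be an instance, and let $Z\subseteq V(G)$ be given such that every node of $H$ has at least one node of $Z$ within distance $r$, and at most $2^a$ nodes of $Z$ within distance $2r$. Then an $a$-reduction of $(H,M)$ can be computed in $O^*(r(a+T))$ rounds.
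\end{lemma}

\begin{proof}
Let $J$ be the largest integer with $2(4B)^J\le r$. Then $1\le J\le\sqrt{\log\log n}$ and $r/(8B\cdot4^J)\le B^J\le r$. Define
\[
s_j=2(4B)^{J-j},\qquad a_0=a,\qquad k_j=\lceil2a_j/B\rceil+B,\qquad a_{j+1}=43k_j,
\]
and let $b=a_J$. By induction, $a/B^j\le a_j\le a(86/B)^j+172B$. Hence $b$ satisfies the stated bounds.

Given \emph{head starts} $h:Z\to\mathbb{Z}_{\ge0}$, let $\sigma(v,z)=\dist(v,z)-h(z)$ and $\sigma(v)=\min_{z\in Z}\sigma(v,z)$. The \emph{frontier} of $v$ with slack $s$ is
\[
F_s(v)=\{z\in Z:\sigma(v,z)\le\sigma(v)+s\}.
\]
We will always have $h\le2r$ and $s\le r$, so the frontier lies within distance $4r$ of $v$.

A call of depth $j$ receives an instance, which we again denote by $(H,M)$, and head starts with $|F_{s_j}(v)|\le2^{a_j}$ for all $v\in V(H)$. It returns an $a_j$-reduction. The call of depth $0$ uses $h=0$.

\emph{Depth $J$.} Each node $v$ picks a center $z$ with $\sigma(v,z)=\sigma(v)$. This center is within distance $3r$. If a neighbor $u$ of $v$ picks $z'$, then $\sigma(v,z')\le\sigma(u)+1\le\sigma(v)+2$, and so $z'\in F_2(v)$. We thus have a $(3r,b)$-clustering and can apply the assumed algorithm.

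\emph{Refining the head starts.} Let $j<J$, and write $s=s_j$, $s'=s_{j+1}=s/(4B)$, and $k=k_j$. Define
\[
\omega(v)=\frac{\deg_H(v)}{2M}\qquad\text{and}\qquad c(z)=2^{-a_j}\sum_{v:\,z\in F_s(v)}\omega(v),
\]
so that $c(Z)\le1$. We compute sets $Z=Z_0\supseteq Z_1\supseteq\dots\supseteq Z_B$ with $c(Z_i)\le2^{-ki}$. Given $Z_i$, let $m_i(v)$ be the minimum of $\sigma(v,\cdot)$ on $Z_i\cap F_s(v)$, and let
\[
A_i(v)=\{z\in Z_i\cap F_s(v):\sigma(v,z)\le m_i(v)+s'\}.
\]
We obtain $Z_{i+1}$ from Lemma~\ref{lem:hit}. The elements are $Z_i$, with costs $2^{ki}c(z)$ and without conflicts. The clients are the nodes $v$ with $|A_i(v)|\ge2^{42k}$, with sets $A_i(v)$ and weights $\omega(v)$.

A node $v$ \emph{fails} if it is a client that is not hit in one of these $B$ applications, or if $Z_B\cap F_s(v)\ne\emptyset$. The failing nodes have total weight at most $B2^{-k}+2^{a_j-kB}\le(B+1)2^{-k}$.

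Let $i(z)$ be the largest $i$ with $z\in Z_i$. We set $h'(z)=h(z)+3s'\,i(z)$, and we define $\sigma'$ and $F'$ from $h'$. Head starts increase by at most $s_j$, and thus by at most $2r$ over all depths. We claim that
\begin{equation}\label{eq:frontier}
|F'_{s'}(v)|\le B\cdot2^{42k}\le2^{a_{j+1}}\qquad\text{for every node $v$ that does not fail.}
\end{equation}

To see this, let $z\in F'_{s'}(v)$ and $i=i(z)$, so that
\begin{equation}\label{eq:score}
\sigma(v,z)\le\sigma'(v)+s'+3s'i.
\end{equation}
Since $\sigma'(v)\le\sigma(v)$ and $s'+3s'B\le s$, we have $z\in F_s(v)$, and hence $i<B$. Since $\sigma'(v)\le m_i(v)-3s'i$, inequality \eqref{eq:score} also gives $z\in A_i(v)$. If $A_i(v)$ met $Z_{i+1}$, then $\sigma'(v)\le m_i(v)+s'-3s'(i+1)$. By \eqref{eq:score}, this would give $\sigma(v,z)\le m_i(v)-s'$, contradicting the definition of $m_i(v)$. As $v$ does not fail, we conclude that $|A_i(v)|<2^{42k}$. Summing over the $B$ possible values of $i$ proves \eqref{eq:frontier}.

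\emph{Depth $j<J$.} We refine the head starts and make a call of depth $j+1$ on the subgraph induced by the nodes that do not fail, with the same bound $M$. At most $2(B+1)2^{-k}M$ edges have a failing endpoint. The number of remaining edges is therefore at most
\[
(2B+3)2^{-k}M\le2^{-k/2}M\le2^{-a_j/B}M,
\]
where we used $k\ge B$. We perform this procedure $B$ times. Each time, we use the remaining graph and the reduced bound, and we start again from the head starts $h$. The result is an $a_j$-reduction.

\emph{Running time.} There are $B^j$ calls of depth $j$. The calls of depth $J$ take $O(r(r+T))$ rounds in total. For $j<J$, the refinements at depth $j$ take $O(B^{j+2}k_jr\log^* n)$ rounds in total. This is $O^*(ra)$, because $B^{j+1}k_j\le B^{j+1}a_{j+1}\le86^Ja+172Br$.
\end{proof}

\subsection{Graphs of Slow Growth}

At the bottom of the recursion, we can derandomize the steps one at a time. As in \cite{GG23}, most of the rounding is done inside the clusters.

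\begin{lemma}\label{lem:direct}
Let $b\ge B$. Given an $(r,b)$-clustering, a $b$-reduction can be computed in $O(b(r+b^2))$ rounds.
\end{lemma}

\begin{proof}
It suffices to remove a $1/480$ fraction of the edges of $H$ in $O(r+b^2)$ rounds. We use Lemma~\ref{lem:luby} with $\theta=1$. Let $\gamma=2^{-b'}$, where $b'=b+\lceil\log\log n\rceil+C=O(b)$ for a large constant $C$.

The center of each cluster $S$ replaces the values $x_u$, for $u\in S$, by multiples $y_u\in[0,1]$ of $\gamma$ such that
\[
|y(A\cap S)-x(A\cap S)|\le\frac{x(A\cap S)}{10}+\frac{2^{-b}}{1000}
\]
for each of the at most $2n$ sets $A$ of the form $A(v)$ or $N^+(u)$. Such values exist. Indeed, round each $x_u$ independently to an adjacent multiple of $\gamma$, preserving its expectation. By a Chernoff bound, each condition fails with probability at most $2\exp(-\Omega(2^{-b}/\gamma))\le n^{-2}$. The center finds the values by exhaustive search, so this takes $O(r+1)$ rounds.

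Each set $A$ lies in a neighborhood and thus meets at most $2^b$ clusters. Hence $|y(A)-x(A)|\le x(A)/10+1/1000$, and $y$ satisfies the conditions of Lemma~\ref{lem:luby}(d). We apply Lemma~\ref{lem:round} with $\eps=1$ to
\[
L(y)=-\sum_{v\in V^*}\deg(v)\,y(A(v))\qquad\text{and}\qquad Q(y)=\sum_{v\in V^*}\deg(v)\,Q_v(y).
\]
Interacting variables are within distance $2$, so this takes $O(b^2)$ rounds. By Lemma~\ref{lem:luby}(a), (c), and (d), the resulting marks dominate nodes of total degree at least $e(H)/240$.
\end{proof}

Combining Lemmas~\ref{lem:recursion} and~\ref{lem:direct} gives our algorithm for slow growth.

\begin{corollary}\label{cor:slow}
Let $r$, $a$, $(H,M)$, and $Z$ be as in Lemma~\ref{lem:recursion}. Then an $a$-reduction of $(H,M)$ can be computed in $O^*(ra+a^3/r^2)$ rounds.
\end{corollary}

\section{Luby's Algorithm with Few Seeds}

In Section~\ref{sec:tables}, we show how to select seeds so that the total error is roughly proportional to the number of seeds. In Section~\ref{sec:luby}, we apply this to many consecutive steps of Luby's algorithm.

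\subsection{Selecting Seeds}\label{sec:tables}

Fix $n$, an integer $r\ge1$, and a finite probability space $\Omega$ of \emph{seeds}.

\begin{definition}[Test System]\label{def:test}
A \emph{test system} of radius $r$ consists of a set of nodes, called \emph{holders}, and at most $n$ tests. A \emph{test} consists of a set $X$ of holders and a real function $f_x$ for each $x\in X$. The arguments of $f_x$ are the seeds of the holders in $X$ within distance $r$ of $x$. If all seeds are drawn independently from $\Omega$, we require that
\begin{equation}\label{eq:test}
\E\Big[\exp\Big(\sum_{x\in Y}f_x\Big)\Big]\le1\qquad\text{for every }Y\subseteq X.
\end{equation}
\end{definition}

The tables and vetoes in the next proof are due to Brandt, Latypov, and Schneider \cite{BLS26}. The last part of the proof is the classic ball carving argument \cite{AP90,LS93}.

\begin{lemma}\label{lem:tables}
Consider a family of at most $2^{n^3}$ labeled networks that is known to all nodes. Suppose that each network in the family defines a test system of radius $r$. Suppose also that each node can determine, from its $O(r)$-hop neighborhood, the tests that contain it and its functions in these tests. For every integer $q\ge1$, the holders can deterministically select seeds in $O(qr)$ rounds such that every test satisfies
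\[
\sum_{x\in X}f_x\le20\,n^{1/q}\ln^2n\cdot|X|.
\]
\end{lemma}

\begin{proof}
\emph{Tables.} For each identifier in $[n]$, draw a table of $n^6$ independent seeds. Fix a network from the family. For a test and a nonempty set $Y\subseteq X$, let $Y^+$ be the set of holders in $X$ within distance $r$ of $Y$. A \emph{candidate} consists of a test, such a set $Y$, and one table position for each holder in $Y^+$. It is a \emph{violation} if the seeds at these positions give
\[
\sum_{x\in Y}f_x>10\,|Y^+|\ln n .
\]

There are at most $n\cdot n^j\cdot n^{6j}$ candidates with $|Y^+|=j$. By \eqref{eq:test} and Markov's inequality, each of them is a violation with probability at most $n^{-10j}$. The expected number of violations is thus at most $n\sum_{j\ge1}n^{-3j}\le1$.

Call candidates \emph{disjoint} if they share no table position. For pairwise disjoint candidates, the events of being a violation are independent. The expected number of sets of $m=n^4$ pairwise disjoint violations is therefore at most $1/m!<2^{-n^3}$. By a union bound, there are tables for which no network in the family has $m$ pairwise disjoint violations. All nodes compute the lexicographically first such tables, without communication.

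\emph{Vetoes.} Each holder $w$ collects its $O(qr)$-hop neighborhood. Among the violations whose set $Y$ lies within distance $2qr$ of $w$, it picks a maximal pairwise disjoint collection. It \emph{vetoes} all table positions used by this collection and informs their holders. In each table, fewer than $nm<n^6$ positions are vetoed in total. Each holder takes the seed at its first position that is not vetoed. By maximality, every violation considered by $w$ uses a vetoed position. The selected seeds therefore satisfy
\begin{equation}\label{eq:local}
\sum_{x\in Y}f_x\le10\,|Y^+|\ln n\qquad\text{whenever $Y\subseteq X$ lies within distance $2qr$ of some holder.}
\end{equation}

\emph{From balls to the whole graph.} This part is used only in the analysis. Fix a test. We partition $X$ in a sequence of passes. At the start of a pass, all holders of $X$ that are not yet in a part are \emph{available}. We repeatedly pick an available holder $w$ and let $Y_j$ be the set of available holders within distance $2rj$ of $w$. Since there are at most $n$ holders, some $j<q$ satisfies $|Y_{j+1}|\le n^{1/q}|Y_j|$. We make $Y_j$ a part and declare $Y_{j+1}$ unavailable. The pass ends when no holder is available.

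Each pass covers at least an $n^{-1/q}$ fraction of the uncovered holders, so there are at most $2n^{1/q}\ln n$ passes. Two parts from the same pass are at distance more than $2r$, so their sets $Y^+$ are disjoint. Summing \eqref{eq:local} over all parts proves the lemma.
\end{proof}

\subsection{Derandomizing Many Steps at Once}\label{sec:luby}

When degrees vary widely, there is an additional difficulty. Nodes of low degree may hold far more seeds than nodes of high degree, and these seeds must not influence the progress among the nodes of high degree. We therefore run a separate process for each range of degrees, and each process ignores those of lower degree. To keep the result independent, the lower processes stay away from all nodes that a higher process could ever mark.

\begin{lemma}\label{lem:seeds}
Let $\kappa$ be an integer with $10\log\log n\le\kappa\le100\log n$, let $K=2^\kappa$, and let $M>0$. Let $H$ be an induced subgraph of $G$ in which each node has an integer \emph{level} $\lambda(v)\ge0$ with $K^{\lambda(v)}\le n$ and $\deg_H(v)\le K^{\lambda(v)+1}$. Suppose that $V(H)$ is partitioned into groups of weak diameter at most $\kappa$, that all nodes of a group $x$ have the same level $\lambda(x)$, and that
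\[
\sum_{v\in V(H)}K^{\lambda(v)}\le2M\qquad\text{and}\qquad\sum_{\text{groups }x}K^{2\lambda(x)}\le K^{-19}M .
\]
In $O(\log n)$ rounds, one can compute an independent set $I$ of $H$ such that $H-N[I]$ has only $O(M/K)$ edges $\{u,v\}$ with $|\lambda(u)-\lambda(v)|\le1$.
\end{lemma}

\begin{proof}
For $i\ge0$, define the \emph{layer} $U_i=\{v:\lambda(v)\in\{i,i+1\}\}$. Every edge that we have to consider lies inside a layer. The assumptions are preserved when nodes are deleted, so we can treat the seven residues of $i$ modulo $7$ one after the other. From now on, $i$ and $j$ range over the nonempty layers of one residue class. These layers are disjoint. Define
\[
D_i=K^{i+2},\qquad\theta_i=\max\{1,K^{i-1}\},\qquad W_i=K^i|U_i|,
\]
and let $g_i$ be the number of groups in the layers $j\ge i$. The nodes of $U_i$ have degree at most $D_i$, and $D_i/\theta_i\le K^3$. The assumptions give
\begin{equation}\label{eq:sums}
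\sum_iW_i\le2M\qquad\text{and}\qquad\sum_iD_i^2g_i\le\sum_{\text{groups }x}2K^{2\lambda(x)+4}\le2K^{-15}M .
\end{equation}

\emph{The random process.} The holder of a group is its member with the smallest identifier, and we identify the group with its holder. A seed is an array of independent \emph{coins} $\xi(u,s)$, for $u,s\in[n]$. Each coin is uniform on the multiples of $1/(20\cdot n!)$ in $[0,1)$. Node $u$ reads its coins $\xi(u,\cdot)$ from the seed of its group. If the seeds are random, all coins in use are thus independent.

Let $T=1000\kappa$, and note that $T\le K$. The \emph{pool} of layer $i$ is
\[
P_i=\{u\in U_i:\xi(u,s)<1/(20\theta_i)\text{ for some }s\le T\}.
\]
Let $H_{i,0}$ be the subgraph induced by the nodes of $U_i$ that have no neighbor in a pool $P_j$ with $j>i$. For $s=1,\dots,T$, we perform a step of Luby's algorithm on $H_{i,s-1}$ with threshold $\theta_i$, in which $u$ is marked if $\xi(u,s)<x_u$. This gives an independent set $I_{i,s}\subseteq P_i$, and we let $H_{i,s}=H_{i,s-1}-N[I_{i,s}]$.

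For any seeds, the union $I$ of all sets $I_{i,s}$ is independent. All layers run in parallel, so $I$ is computed in $O(\kappa)$ rounds once the seeds are fixed. We now define tests that certify the progress of this process.

\emph{Pool tests.} For each layer $i$, there is a test on the groups of this layer with
\[
f_x=|P_i\cap x|-T|x|/\theta_i.
\]
The nodes join $P_i$ independently, each with probability at most $T/(20\theta_i)$. An indicator variable $Z$ of mean $\mu$ has $\E[e^Z]\le e^{(e-1)\mu}$, so \eqref{eq:test} holds.

\emph{Step tests.} Fix $i$ and $s$, and write $D=D_i$ and $\Lambda=K^{12}D^2$. For a node $v$ of $H_{i,s-1}$ that is dominated in step $s$, let $\gamma_v$ be its degree in $H_{i,s-1}$. For all other $v\in U_i$, let $\gamma_v=0$. Let $\bar\gamma_v=\E[\gamma_v\mid H_{i,s-1}]$. The test for $(i,s)$ consists of the $g_i$ groups in the layers $j\ge i$. For a group $x$ in layer $i$, we let
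\[
f_x=\frac1\Lambda\sum_{v\in x}\Big(\bar\gamma_v-\gamma_v-\frac D{K^3}\Big),
\]
and for the other groups we let $f_x=0$. These functions depend only on seeds of groups in the layers $j\ge i$ within distance $O(\kappa)$.

To verify \eqref{eq:test}, fix a set $Y$ of groups, let $V_Y$ be the set of their nodes in $U_i$, and let $\Sigma=\sum_{v\in V_Y}\gamma_v$. We condition on $H_{i,s-1}$, and we take degrees and neighborhoods in this graph. The graph does not depend on the coins of layer $i$ for step $s$. The marks $X_u$ are therefore independent, with means $x_u\le p:=1/(20\theta_i)$. Define
\[
\alpha(u)=\sum_{v\in V_Y\cap N(u)}\deg(v)\qquad\text{and}\qquad\beta(u)=\alpha(u)+p\sum_{w\in N(u)}\alpha(w).
\]
We have $\alpha(u)\le D^2$ and $\sum_u\alpha(u)\le D^2|V_Y|$. Since $1+pD\le K^3$, it follows that
\[
\beta(u)\le K^3D^2\qquad\text{and}\qquad\sum_u\beta(u)\le K^3D^2|V_Y|.
\]

Reveal the marks from the last node in the order to the first, and consider the Doob martingale of $\Sigma$. Flipping $X_u$ can change the membership in $I(X)$ only for $u$ and for marked earlier neighbors of $u$. When $X_u$ is revealed, these neighbors are still unrevealed, and each of them is marked with probability at most $p$. Changing the membership of a node $w$ changes $\Sigma$ by at most $\alpha(w)$. The martingale increment at $u$ is thus $(X_u-x_u)\delta_u$, where $\delta_u$ is determined by the marks revealed before and $|\delta_u|\le\beta(u)\le\Lambda$. Applying $e^y\le1+y+y^2$, valid for $|y|\le1$, to each increment gives
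\[
\E\Big[\exp\Big(\frac{\E[\Sigma]-\Sigma}\Lambda\Big)\Big]
\le\exp\Big(\frac p{\Lambda^2}\sum_u\beta(u)^2\Big)
\le\exp\Big(\frac{K^9D^3|V_Y|}{\Lambda^2}\Big)
=\exp\Big(\frac{D|V_Y|}{K^3\Lambda}\Big).
\]
This is \eqref{eq:test} conditioned on $H_{i,s-1}$, and averaging removes the conditioning.

\emph{Selecting the seeds.} There are fewer than $n$ tests. For fixed $\kappa$ and a fixed residue, the test system is determined by $G$, $H$, the levels, and the groups. For these, there are fewer than $2^{n^3}$ possibilities. We apply Lemma~\ref{lem:tables} with radius $O(\kappa)$ and $q=\lceil(\log n)/\kappa\rceil$, which takes $O(\log n)$ rounds. Since $20n^{1/q}\ln^2n\le K^2$, the selected seeds satisfy, for all $i$ and $s$,
\begin{align}
|P_i|&\le T|U_i|/\theta_i+K^2g_i,\label{eq:pool}\\
\sum_{v\in U_i}\gamma_v&\ge\sum_{v\in U_i}\bar\gamma_v-W_i/K-K^{14}D_i^2g_i.\label{eq:step}
\end{align}

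\emph{Counting the remaining edges.} The nodes of $H_{i,s-1}$ of degree less than $\theta_i$ have total degree at most $W_i/K$. By Lemma~\ref{lem:luby}, we thus have
\[
\sum_{v\in U_i}\bar\gamma_v\ge\frac1{120}\Big(\frac{e(H_{i,s-1})}2-\frac{W_i}K\Big).
\]
Step $s$ removes at least $\frac12\sum_v\gamma_v$ edges, so \eqref{eq:step} yields
\[
e(H_{i,s})\le\Big(1-\frac1{480}\Big)e(H_{i,s-1})+\frac{W_i}K+K^{14}D_i^2g_i .
\]
We have $e(H_{i,0})\le K^2W_i$ and $(1-1/480)^T\le K^{-3}$. Hence $e(H_{i,T})=O(W_i/K+K^{14}D_i^2g_i)$. By \eqref{eq:sums}, these numbers sum to $O(M/K)$.

It remains to count the edges inside a layer $U_i$ that are not in $H_{i,0}$. Each of them has an endpoint adjacent to a higher pool. A node of $P_j$ has at most $D_j$ neighbors, and its neighbors in lower layers have degree at most $K^{-7}D_j$. By \eqref{eq:pool} and \eqref{eq:sums}, the number of these edges is at most
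\[
\sum_j|P_j|\,K^{-7}D_j^2\le\sum_j\big(TK^{-2}W_j+K^{-5}D_j^2g_j\big)=O(M/K).\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:seeds}]
Give all nodes the level $\lfloor(\log D)/\kappa\rfloor$, and apply Lemma~\ref{lem:seeds} with $M=hD$.
\end{proof}

\section{Computing a Maximal Independent Set}\label{sec:main}

We now combine the algorithms for slow growth and for few seeds into one phase of the MIS algorithm.

\begin{lemma}\label{lem:phase}
Let $r$ and $t$ be integers with $8B\le r\le t\le\log n$. Given an instance $(H,M)$ with an $(r,t)$-clustering, a $t$-reduction can be computed in $O^*(\log n+rt+t^3/r^2)$ rounds.
\end{lemma}

\begin{proof}
We describe a procedure that leaves $O(2^{-t}M)$ edges. This is at most $2^{-t/2}M$, so it suffices to run the procedure twice. We ignore isolated nodes. Throughout, $d(v)$ denotes the degree of $v$ at the start of the procedure. Let
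\[
\kappa=87t,\qquad K=2^\kappa,\qquad\lambda(v)=\lfloor(\log d(v))/\kappa\rfloor,
\]
so that $K^{\lambda(v)}\le d(v)<K^{\lambda(v)+1}$. An edge is \emph{steep} if the levels of its endpoints differ by at least $2$, and it is \emph{flat} otherwise. Recall that $2^t$ exceeds every fixed power of $\log n$.

\medskip
\emph{Step 1: Steep edges.} A neighbor $u$ of $v$ is \emph{low} if $d(u)\le d(v)/K$. For every steep edge, one endpoint is a low neighbor of the other. A node $v$ is \emph{needy} if it has at least $2^{-t}d(v)$ low neighbors. A needy node picks a cluster $C(v)$ that contains at least $2^{-2t}d(v)$ of its low neighbors. We let $i(v)=\lceil\log d(v)\rceil$, which is at least $\kappa$ for a needy node.

For $\kappa\le i\le\lceil\log n\rceil$, let $V_i=\{u:d(u)\le2^i/K\}$. The center of each cluster $C$ chooses a set $Z_{i,C}\subseteq V_i\cap C$ with two properties.
\begin{itemize}
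\item Every needy node $v$ with $i(v)=i$ and $C(v)=C$ has at least $2^{84t}$ neighbors in $Z_{i,C}$.
\item Every $u\in V_i$ has at most $6\log n$ neighbors in $Z_{i,C}$.
\end{itemize}
To see that such a set exists, include each node of $V_i\cap C$ independently with probability $K/2^i$. The expected numbers of neighbors are at least $2^{85t-1}$ in the first case and at most $1$ in the second, so Chernoff bounds and a union bound apply.

We now use Lemma~\ref{lem:hit} with $k=2t$. The elements are the pairs $(u,i)$ with $u\in Z_{i,C}$ for some $C$, and they have cost $0$. The conflict set of $(u,i)$ consists of the elements $(w,j)$ for which $w$ is a neighbor of $u$ and $j\ge i$. Since $u\in V_j$ for all $j\ge i$, this set has size at most $2^t\cdot O(\log^2n)\le2^k$. The clients are the needy nodes. A client $v$ has weight $d(v)/(2M)$, and its set consists of the elements $(u,i(v))$ for which $u$ is a neighbor of $v$.

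For two elements at adjacent nodes, at least one is in the conflict set of the other. The nodes that occur in the output thus form an independent set. We add it to the solution. A steep edge can remain only if its endpoint of higher degree is not needy or is not hit. The number of remaining steep edges is therefore at most $2^{-t}\cdot2M+2^{-2t}\cdot2M$.

\medskip
\emph{Step 2: Classifying by growth.} This step refers to the graph $H$ before the deletions of Step~1. A \emph{cell} is the set of all nodes with a given center and a given level. A cell $x$ of level $\lambda(x)$ is \emph{large} if it has at least $K^{\lambda(x)-2}$ nodes, and it is \emph{small} otherwise.

The flat edges of a node $v$ lead into at most $3\cdot2^t$ cells, and each small cell among them has fewer than $K^{\lambda(v)-1}\le d(v)/K$ nodes. Hence at most $6\cdot2^tM/K\le2^{-t}M$ flat edges have an endpoint in a small cell.

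The total degree of a large cell $x$ is at least $K^{2\lambda(x)-2}$. The costs $c(x)=K^{2\lambda(x)-2}/(2M)$ of the large cells therefore sum to at most $1$. Let $k'=24\kappa$. For a large cell $x$, let $A(x)$ be the set of large cells of the same level whose centers are within distance $4r$ of the center of $x$. We call $x$ \emph{crowded} if $|A(x)|\ge2^{42k'}$.

We apply Lemma~\ref{lem:hit} with parameter $k'$ and without conflicts. The elements are the large cells. The clients are the crowded cells, each weighted by its total degree divided by $2M$. We obtain a set $S$ of large cells with
\begin{equation}\label{eq:few}
\sum_{x\in S}K^{2\lambda(x)}\le2K^{-22}M,
\end{equation}
such that at most $2K^{-24}M$ edges have an endpoint in a crowded cell that is not hit by $S$.

\medskip
\emph{Step 3: Slow growth.} Let $H'$ be the subgraph induced by the remaining nodes in large cells that are not crowded, and let $Z$ be the set of centers of these cells. Every node $v$ of $H'$ has its own center within distance $r$. The nodes of $Z$ within distance $2r$ of $v$ are at pairwise distance at most $4r$. For each level, they are thus the centers of fewer than $2^{42k'}$ of these cells, as the cells would otherwise be crowded. There are fewer than $2^t$ levels, so $v$ has at most $2^a$ nodes of $Z$ within distance $2r$, where $a=42k'+t=O(t)$.

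By Corollary~\ref{cor:slow}, we can compute an $a$-reduction of $(H',M)$ in $O^*(rt+t^3/r^2)$ rounds. We add it to the solution.

\medskip
\emph{Step 4: Fast growth.} Call a node \emph{covered} if it lies in a crowded cell that is hit by $S$. Let $H''$ be the subgraph induced by the remaining nodes that are covered or are joined to a covered node by a flat edge of $H$. Each node $v$ of $H''$ can pick a cell $x(v)\in S$ whose center is within distance $5r+1$ of $v$ and whose level differs from $\lambda(v)$ by at most $1$.

We put two nodes in the same group if they have the same level and pick the same cell. The groups have weak diameter at most $10r+2\le\kappa$. Each cell of $S$ gives rise to at most three groups, so \eqref{eq:few} implies
\[
\sum_{\text{groups }x}K^{2\lambda(x)}\le3K^2\cdot2K^{-22}M\le K^{-19}M .
\]
We also have $\sum_vK^{\lambda(v)}\le\sum_vd(v)\le2M$. Lemma~\ref{lem:seeds} thus applies to $H''$. In $O(\log n)$ rounds, it finds an independent set that leaves only $O(M/K)$ flat edges of $H''$. We add this set to the solution.

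\medskip
\emph{Conclusion.} Step~1 bounds the number of remaining steep edges. Step~2 bounds the number of flat edges with an endpoint in a small cell or in a crowded cell that is not hit. Any other flat edge either has both endpoints in large cells that are not crowded, or has a covered endpoint. These two kinds of edges are handled by Steps~3 and~4, respectively. In total, $O(2^{-t}M)$ edges remain. Steps~1 and~2 take $O(rt\log^* n)$ rounds, and the claimed running time follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
We apply Lemma~\ref{lem:recursion} to the instance $(G,n^2)$ with
\[
Z=V(G),\qquad a=\lceil3\log n\rceil,\qquad r=\lceil\log^{2/5}n\rceil .
\]
Let $t$ be the value $b$ provided by the lemma. Then $a/r\le t=O^*(\log^{3/5}n)$, and in particular $3r\le t\le\log n$. By Lemma~\ref{lem:phase}, a $t$-reduction of an instance with a $(3r,t)$-clustering can be computed in
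\[
T=O^*\big(\log n+rt+t^3/r^2\big)=O^*(\log n)
\]
rounds. We therefore obtain an $a$-reduction $I$ of $(G,n^2)$ in $O^*(r(a+T))=O^*(\log^{7/5}n)$ rounds. Since $2^{-a}n^2<1$, the graph $G-N[I]$ has no edges. Adding all of its nodes to $I$ gives an MIS of $G$.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor:coloring}]
We use the reduction of \cite{Lub86,Lin92}. Shorten each list to exactly $\deg(v)+1$ colors. Form a graph on the pairs $(v,c)$, where $c$ is in the list of $v$. Two pairs are adjacent if they belong to the same node, or if they have the same color and belong to adjacent nodes. We name a pair by the identifier of $v$ and the position of $c$ in its list, which gives identifiers in $[n^2]$. The network can simulate this graph with constant overhead.

An MIS of this graph contains at most one pair of each node. The neighbors of $v$ therefore exclude at most $\deg(v)$ of the pairs of $v$, and by maximality the MIS contains exactly one of them. The selected pairs form a proper list coloring, and the claim follows from Theorem~\ref{thm:main}.
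\end{proof}

\begin{thebibliography}{AGLP89}
\small

\bibitem[ABI86]{ABI86}
N.~Alon, L.~Babai, and A.~Itai.
A fast and simple randomized parallel algorithm for the maximal independent set problem.
\emph{J. Algorithms}, 7(4):567--583, 1986.

\bibitem[AGLP89]{AGLP89}
B.~Awerbuch, A.~V.~Goldberg, M.~Luby, and S.~A.~Plotkin.
Network decomposition and locality in distributed computation.
In \emph{Proc. FOCS}, 1989.

\bibitem[AP90]{AP90}
B.~Awerbuch and D.~Peleg.
Sparse partitions.
In \emph{Proc. FOCS}, 1990.

\bibitem[BBd+26]{BBD26}
A.~Balliu, S.~Brandt, F.~d'Amore, K.~Kashyap, F.~Kuhn, Y.~Maus, D.~Olivetti, G.~Schmid, and J.~Suomela.
A lower bound for distributed vertex coloring.
arXiv:2612.21181.

\bibitem[BBH+21]{BBH21}
A.~Balliu, S.~Brandt, J.~Hirvonen, D.~Olivetti, M.~Rabie, and J.~Suomela.
Lower bounds for maximal matchings and maximal independent sets.
\emph{J. ACM}, 68(5), 2021.

\bibitem[BE13]{BE13}
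L.~Barenboim and M.~Elkin.
\emph{Distributed Graph Coloring: Fundamentals and Recent Developments}.
Morgan \& Claypool, 2013.

\bibitem[BLS26]{BLS26}
S.~Brandt, R.~Latypov, and P.~Schneider.
Deterministic distributed maximal matching in nearly-logarithmic time.
arXiv:2612.43798.

\bibitem[FGG+23]{FGG23}
S.~Faour, M.~Ghaffari, C.~Grunau, F.~Kuhn, and V.~Rozho\v{n}.
Local distributed rounding: Generalized to MIS, matching, set cover, and beyond.
In \emph{Proc. SODA}, 2023.

\bibitem[GG23]{GG23}
M.~Ghaffari and C.~Grunau.
Faster deterministic distributed MIS and approximate matching.
In \emph{Proc. STOC}, 2023.

\bibitem[GG24]{GG24}
M.~Ghaffari and C.~Grunau.
Near-optimal deterministic network decomposition and ruling set, and improved MIS.
In \emph{Proc. FOCS}, 2024.

\bibitem[GG26]{GG26}
M.~Ghaffari and C.~Grunau.
Faster deterministic distributed matching: Breaking the log-squared barrier.
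arXiv:2612.31570.

\bibitem[GK21]{GK21}
M.~Ghaffari and F.~Kuhn.
Deterministic distributed vertex coloring: Simpler, faster, and without network decomposition.
In \emph{Proc. FOCS}, 2021.

\bibitem[KS26]{KS26}
S.~Khoury and A.~Schild.
No truly sublogarithmic-round algorithm for distributed MIS in the LOCAL model.
arXiv:2610.18215.

\bibitem[Kuh20]{Kuh20}
F.~Kuhn.
Faster deterministic distributed coloring through recursive list coloring.
In \emph{Proc. SODA}, 2020.

\bibitem[Lin92]{Lin92}
N.~Linial.
Locality in distributed graph algorithms.
\emph{SIAM J. Comput.}, 21(1):193--201, 1992.

\bibitem[LS93]{LS93}
N.~Linial and M.~Saks.
Low diameter graph decompositions.
\emph{Combinatorica}, 13(4):441--454, 1993.

\bibitem[Lub86]{Lub86}
M.~Luby.
A simple parallel algorithm for the maximal independent set problem.
\emph{SIAM J. Comput.}, 15(4):1036--1053, 1986.

\bibitem[MPX13]{MPX13}
G.~L.~Miller, R.~Peng, and S.~C.~Xu.
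Parallel graph decompositions using random shifts.
In \emph{Proc. SPAA}, 2013.

\bibitem[PS96]{PS96}
A.~Panconesi and A.~Srinivasan.
On the complexity of distributed network decomposition.
\emph{J. Algorithms}, 20(2):356--374, 1996.

\bibitem[RG20]{RG20}
V.~Rozho\v{n} and M.~Ghaffari.
Polylogarithmic-time deterministic network decomposition and distributed derandomization.
In \emph{Proc. STOC}, 2020.

\end{thebibliography}

\end{document}
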